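# Domain Wall Networks and Electronic Spectra of Relaxed Twisted Bilayer Graphene at Small Angles

Claude

*Autonomous unpublished manuscript*

**Abstract.** At small twist angles, mechanical relaxation reorganizes bilayer graphene and the Bistritzer–MacDonald model ceases to apply. Starting from the continuum relaxation energy, we determine what replaces it. We first prove that every ground state is a triangular network of Bernal domains separated by shear walls of fixed width. The walls are straight up to errors exponentially small in the distance to the junctions. No symmetry or ansatz is imposed, and the result covers the first-principles stacking energy of graphene. It follows that the hopping range in momentum space is exactly of the order of the inverse angle. We then prove that, under an interlayer bias, the Bloch spectrum inside the Bernal gap is that of a Chalker–Coddington network, up to errors exponentially small in the moiré length.

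## 1. Introduction

Two sheets of graphene twisted by much less than one degree do not remain rigid. Microscopy shows large triangles of AB and BA stacking separated by narrow walls [1, 23]. The same pattern appears on numerically minimizing an energy that couples linear elasticity to a generalized stacking fault energy (GSFE) [6, 19]. Massatt, Carr, and Luskin [17] used this relaxation as the input to a momentum space algorithm for electronic observables. They assumed that the displacement sharpens in configuration space like the inverse twist angle, and found that the three-term model of Bistritzer and MacDonald (BM) [3] is then inadequate. This leaves two questions: what are the minimizers, and which electronic model takes over?

On the first question, Cazeaux, Clark, Engelke, Kim, and Luskin [7] analyzed an isolated wall and proved an $L^2$ gradient bound consistent with walls of fixed width. Superpositions of one-dimensional walls have served as trial states [9, 20]. To our knowledge it has not been proved, even in a weak limit, that minimizers form a triangular network.

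On the second, San-Jose and Prada [21] predicted a network of conducting channels under bias. Efimkin and MacDonald [10] described it by a phenomenological model of Chalker–Coddington type [8]. Bal, Cazeaux, Massatt, and Quinn [2] proved quantization of the current along a prescribed wall and through a prescribed junction. Kong, Luskin, and Watson [15] recently justified a relaxed continuum Hamiltonian in the magic angle scaling, leaving small angles at fixed material parameters for future work.

In this work, we answer both questions within the standard continuum models. The main result, Theorem 2.1, describes every global minimizer at the scale of the wall width and gives its energy up to $O(\theta)$. Theorem 2.2 deduces the regularity assumed in [17] and shows that it is sharp. Our second result, Theorem 3.1, derives the network model for the Hamiltonian built from these minimizers.

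The key to the mechanical problem is an explicit calibration, which writes the energy as the cost of the triangular network plus a nonnegative excess. Identities of this kind go back to Bogomolny [4], and have been used for junctions and thin walls in [11, 14, 16]. Here the excess of a minimizer stays bounded while the cell grows. We combine this with a monotonicity argument and a decay estimate of Saint-Venant type [22]. The spectral argument adapts the scattering approach to thin networks of [12, 18].

We treat pure twists, and we take the continuum Hamiltonian as given. We do not prove that the core of the junction is unique, so its scattering matrix is obtained along subsequences.

Section 2 collects the notation and the results on relaxation. Section 3 formulates the network model. The proofs are in Section 4, and Appendix A checks our assumption for graphene.

## 2. Relaxation in Real, Configuration, and Momentum Space

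### 2.1. Notation

Let $J$ be the rotation by $\pi/2$, let $e_1,e_2,e_3$ be unit vectors with zero sum, and put $n_j=J^Te_j$. For a disregistry $v\in\mathbb R^2$ we write $v_j=e_j\cdot v$.

*Configuration space.* The AA stackings form the lattice $\mathcal R=\{v: v_j\in\pi\mathbb Z\text{ for all }j\}$. The lines $v_j\in\pi\mathbb Z$ cut the plane into *triangles*. Their centers, the AB and BA stackings, are called *wells*, and $a(v)$ is the center of the triangle containing $v$. Joining the wells of adjacent triangles gives a honeycomb $\mathcal H$. An edge of type $j$ has the form $m+[-\frac\pi3,\frac\pi3]e_j$ with $e_j\cdot m\in\pi\mathbb Z$. On it, $v_i\in[\frac\pi3,\frac{2\pi}3]+\pi\mathbb Z$ for $i\ne j$.

*Real space.* The moiré lattice $\mathcal R_\theta=(\theta J)^{-1}\mathcal R$ has cell $\Gamma_\theta$ and is generated by the vectors $\ell e_j$, where $\ell=2\pi/(\sqrt3\theta)$. We put
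$$r(x)=\operatorname{dist}(x,\mathcal R_\theta),\qquad \mathcal N=\bigcup_j\{x:\theta n_j\cdot x\in\pi\mathbb Z\}.$$
The rhombus $D_j$ consists of the points whose distance to the net $\mathcal N$ is attained on $[0,\ell e_j]$. The lattice translates of $D_1,D_2,D_3$ tile the plane.

*Energy.* The relative displacement $u$ of the layers is $\mathcal R_\theta$-periodic, and $v(x)=\theta Jx+u(x)$ is the local disregistry. In dimensionless form, the energy of [6, 19] is
$$\mathcal E(u)=\int_{\Gamma_\theta}\Big(|\varepsilon(u)|^2+\frac{\kappa-1}2(\operatorname{div}u)^2+\Phi(v)\Big)dx .\tag{2.1}$$
Here $\varepsilon(u)$ is the symmetric gradient, $\kappa>0$ is the ratio of the bulk to the shear modulus, $\Phi$ is the GSFE, and $\theta$ is the twist angle times a material constant. Minimizers exist by the direct method.

*Walls.* Let $g$ be the $\pi$-periodic function equal to $\sqrt{2\Phi(m+se_j)}$ for $|s|\le\pi/3$, where $m$ is the midpoint of an edge of type $j$, and equal to zero for $\pi/3\le|s|\le\pi/2$. Define the wall tension $\tau$ and the profile $q$ by
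$$\tau=\int_{-\pi/3}^{\pi/3}g,\qquad q'=g(q),\quad q(0)=0 .$$
A *kink* is a map $x\mapsto m+q(n_j\cdot x-h)e_j$. We write $\mu_j=\frac\pi{\sqrt3}Je_j$, the midpoint of an edge of type $j$. Finally,
$$\Sigma(v)=\sum_j g(v_j)\,e_j\otimes n_j,\qquad Q(v)=\Phi(v)-\tfrac12|\Sigma(v)|^2,$$
with the Frobenius norm. Constants $c,C>0$ may change from line to line and never depend on $\theta$ or on the minimizer.

### 2.2. Ground States

**Assumption 2.1.** The function $\Phi$ is real analytic, is invariant under the isometries of $\mathcal H$, vanishes at the wells, and is positive elsewhere. Moreover, $Q(v)\ge c\operatorname{dist}(v,\mathcal H)^2$.

**Proposition 2.1.** *For $0\le p_2\le0.1$ and $0\le p_3\le0.03$, Assumption 2.1 holds for*
$$\Phi(v)=\sum_j\cos2v_j-p_2\sum_{i<j}\cos2(v_i-v_j)-p_3\sum_j\cos4v_j+\text{const},$$
*with the constant chosen so that $\Phi$ vanishes at the wells.*

*Proof.* See Appendix A. ∎

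The case $p_2=p_3=0$ is the model of [19]. The first-principles fit for graphene in [6, Table I] has $p_2\approx0.092$ and $p_3\approx0.023$. Assumption 2.1 is in force from now on.

**Theorem 2.1.** *For small $\theta$, every minimizer of (2.1) has the following properties after a translation of $x$.*

*(i) For all $x$,*
$$|v(x)-a(\theta Jx)|+|\nabla v(x)|\le Ce^{-c\operatorname{dist}(x,\mathcal N)} .$$

*(ii) For $j=1,2,3$ there are numbers $|h_j|\le C$, $|\beta_j|\le C\theta$ and a profile $U_j:\mathbb R\to\mathbb R^2$ with*
$$\|U_j-\mu_j-qe_j\|_{C^1}\le C\theta,\qquad |U_j'(s)|\le Ce^{-c|s|},\qquad U_j(\pm\infty)=\mu_j\pm\tfrac\pi3e_j,$$
*such that the straight wall $W_j(x)=U_j(n_j\cdot x-h_j-\beta_je_j\cdot x)$ satisfies*
$$|v-W_j|+|\nabla(v-W_j)|\le Ce^{-cr(x)}\quad\text{on }D_j .$$

*(iii) There is a constant $\mathcal E_*$, depending only on $\Phi$ and $\kappa$, such that*
$$\min\mathcal E=3\tau\ell+\mathcal E_*+O(\theta).$$

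*Proof.* See Sections 4.1–4.4. ∎

Thus each moiré cell contains three walls and a single six-fold junction of bounded size.

**Remark 2.1.** The identity (4.1) below holds on any supercell. Hence enlarging the period cannot lower the energy per moiré cell by more than $O(1)$.

### 2.3. Hopping Range in Momentum Space

In configuration space the displacement is the $\mathcal R$-periodic function $\mathfrak u(b)=u((\theta J)^{-1}b)$. With $K_j=\frac2{\sqrt3}n_j$ and the well $a_0=\frac{2\pi}3e_3$, the BM tunneling matrix at disregistry $v$ is
$$T(v)=\begin{pmatrix}w_0f(v)&w_1f(v-a_0)\\ w_1f(v+a_0)&w_0f(v)\end{pmatrix},\qquad f(v)=\sum_je^{iK_j\cdot v},$$
where $w_0\in\mathbb R$ and $w_1>0$. It satisfies $T(v+R)=e^{iK_1\cdot R}T(v)$ for $R\in\mathcal R$. The hopping amplitudes in momentum space are the Fourier coefficients of $T(b+\mathfrak u(b))$, indexed by $K_1$ plus the reciprocal lattice. Without relaxation only $K_1,K_2,K_3$ occur.

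**Theorem 2.2.** *For the minimizers of Theorem 2.1 the following hold.*

*(i) The function $\mathfrak u$ is holomorphic on $|\operatorname{Im}b|<c\theta$, with $|\mathfrak u|\le C$ and $|\operatorname{Im}\mathfrak u|\le C|\operatorname{Im}b|/\theta$. The Fourier coefficients of $\mathfrak u$ and of $T(b+\mathfrak u(b))$ at $G$ are bounded by $Ce^{-c\theta|G|}$.*

*(ii) Uniformly in the integer $k\ge1$, $\ \hat{\mathfrak u}(2ke_j)=e_j/(3ik)+O(\theta)$.*

*(iii) The diagonal hopping amplitudes are $O(\theta)$. The off-diagonal amplitudes at $K_1,K_2,K_3$ are $81/(8\pi^2)+O(\theta)$ times their unrelaxed values. They carry the fraction $2187/(32\pi^4)+O(\theta)\approx0.70$ of the sum of the squared off-diagonal amplitudes.*

*Proof.* See Section 4.5. ∎

**Remark 2.2.** Part (i) is the sharpening rate assumed in [17, Section 3.2]. By (ii), the coefficients decay only algebraically up to $|G|\sim1/\theta$, so the rate cannot be improved. The vanishing of the diagonal amplitudes was observed numerically in [5]. By (iii), about 30% of the remaining weight stays outside the three BM terms as $\theta\to0$.

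## 3. Network Model

### 3.1. Hamiltonian and Channels

For $d\in\mathbb R^2$ let $\gamma(d)=\operatorname{diag}(\sigma\cdot d,\sigma\cdot d)$, with $\sigma=(\sigma_1,\sigma_2)$ the Pauli matrices. On $L^2(\mathbb R^2;\mathbb C^4)$ we consider the relaxed single-valley Hamiltonian with bias $\Delta>0$ (compare [15]):
$$H=-i\gamma\cdot\nabla+V,\qquad V=\mathcal V(v,\nabla v),\qquad \mathcal V(v,F)=\begin{pmatrix}\Delta+B_1(F)&T(v)\\T(v)^*&-\Delta+B_2(F)\end{pmatrix}.$$
The strain terms $B_1,B_2$ are Hermitian matrices depending linearly on $F+F^T$. For $\lambda\in\mathcal R_\theta$ put $P_\lambda=\operatorname{diag}(e^{iK_1\cdot\theta J\lambda}I,I)$. The Bloch operator $H(k)$ is $H$ acting on functions with $\psi(x+\lambda)=e^{ik\cdot\lambda}P_\lambda\psi(x)$.

At a well $a$, the bulk operator $H_a=-i\gamma\cdot\nabla+\mathcal V(a,0)$ describes a biased Bernal bilayer. It has the spectral gap $(-\Delta_0,\Delta_0)$ with $\Delta_0=3w_1\Delta/\sqrt{9w_1^2+4\Delta^2}$.

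An ideal wall of type $j$ has the fiber operators
$$\mathfrak h_j(\xi)=\gamma(e_j)\xi-i\gamma(n_j)\partial_s+\mathcal V\big(\mu_j+q(s)e_j,\;q'(s)e_j\otimes n_j\big)$$
on $L^2(\mathbb R;\mathbb C^4)$. Their spectrum in the gap consists of analytic eigenvalue branches. A *channel* at energy $E$ is a point $(\xi,E)$ of a branch, counted with multiplicity. We call $E$ *regular* if, for each $j$ and $\xi$, the slopes of the branches through $(\xi,E)$ are nonzero and of one sign. Let $M_j^\pm$ count the channels of positive and negative slope, and put $M=\sum_j(M_j^++M_j^-)$.

### 3.2. Secular Equation

**Theorem 3.1.** *Take minimizers with $\theta\to0$, translated as in Theorem 2.1. Pass to a subsequence along which $v$ converges locally uniformly and $h_j$, $\ell\beta_j$ converge. There is a countable, relatively closed set $\mathcal Z\subset(-\Delta_0,\Delta_0)$ such that every other energy in the gap has an interval $I$ around it on which the following hold for small $\theta$.*

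*(i) There are Hermitian matrices $\Xi_j^\pm(E)$ of size $M_j^\pm$ and a unitary matrix $S(E)$ of size $M$, all analytic in $E$ uniformly in $\theta$. The eigenvalues of $\Xi_j^\pm$ are the channel momenta up to $O(\theta)$, and $S$ converges to the scattering matrix of the limiting junction.*

*(ii) Put $\ell_j=\ell(1+\beta_j^2)^{-1/2}$. For every $k$, the eigenvalues of $H(k)$ in $I$ and the roots of*
$$\det\big(1-S(E)D(E,k)\big)=0,\qquad D(E,k)=\bigoplus_{j,\pm}e^{\pm i(\ell_j\Xi_j^\pm(E)-\ell k\cdot e_j)},\tag{3.1}$$
*can be matched one to one with errors at most $e^{-c\ell}$. Only those within $e^{-c\ell}$ of the ends of $I$ may be left unmatched. Eigenvalues are counted with multiplicity, and roots with multiplicity $\dim\ker(1-SD)$.*

**Corollary 3.1.** *For $[E_1,E_2]\subset I$ and every $k$, the number of eigenvalues of $H(k)$ in $[E_1,E_2]$ is*
$$\frac\ell{2\pi}\sum_{\mathrm{channels}}|\xi(E_2)-\xi(E_1)|+O(1).$$
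*If $M>0$, every subinterval of $I$ of length $C\theta$ contains an eigenvalue of $H(k)$.*

*Proof of both.* See Section 4.6. ∎

**Remark 3.1.** The bulk-interface correspondence gives a net number of two channels per wall and valley [2]. This fact is not used below. The size of (3.1) is independent of $\theta$, whereas the momentum space matrices of [17] grow like $\theta^{-2}$.

## 4. Proofs

### 4.1. Proof of the calibration identity and uniform bounds

We begin with consequences of Assumption 2.1. Write $v=m+se_j+yn_j$, where $m+se_j$ is the nearest point of $\mathcal H$. Since $|\Sigma(v)|\ge g(s)$ and $\Phi$ is even in $y$,
$$cy^2\le Q(v)\le\Phi(v)-\Phi(m+se_j)\le Cy^2 .$$
So on each closed edge, $D^2\Phi$ is diagonal in the basis $e_j,n_j$, with positive transverse entry. By threefold symmetry it is positive definite at the wells. Hence $g$ is Lipschitz and $q$ converges exponentially to $\pm\pi/3$.

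Define the excess density
$$X(v)=\tfrac12|\nabla v-\Sigma(v)|^2+\tfrac\kappa2(\operatorname{div}v)^2+Q(v).$$
Since $\operatorname{tr}\Sigma=0$, it is comparable to
$$\mathfrak e=|\nabla v-\Sigma(v)|^2+\operatorname{dist}(v,\mathcal H)^2 .$$
For periodic $u$,
$$\int|\varepsilon(u)|^2=\tfrac12\int\big(|\nabla v|^2+(\operatorname{div}v)^2\big)-\theta^2|\Gamma_\theta| .$$
If $\Psi'=g$, then $\Sigma(v):\nabla v=\sum_j\partial_{n_j}\Psi(v_j)$. The function $\Psi(v_j)-\tau\theta n_j\cdot x/\pi$ is periodic, so each term integrates to $\tau\theta|\Gamma_\theta|/\pi=\tau\ell$. This proves
$$\mathcal E(u)=3\tau\ell-\frac{2\pi^2}{\sqrt3}+\int_{\Gamma_\theta}X(v)\,dx.\tag{4.1}$$

Call the kinks and the constant maps to wells *flat states*. They have $\mathfrak e=0$. Conversely, if $\mathfrak e=0$ on a disc, then $v$ agrees with a flat state at the center. It agrees with it on the whole disc, by uniqueness for $\nabla v=\Sigma(v)$ along segments.

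The trial state
$$\sum_je_j\sum_{k\in\mathbb Z}\Big(q(n_j\cdot x-k\pi/\theta)+\tfrac\pi3\operatorname{sgn}k\Big)$$
is admissible. At most one line of $\mathcal N$ passes at distance less than $r(x)/2$ from $x$. So near $x$ the trial state is within $Ce^{-cr(x)}$ of a flat state in $C^1$, and its excess is bounded. Therefore every minimizer satisfies
$$\int_{\Gamma_\theta}\mathfrak e\,dx\le C.\tag{4.2}$$

With $\mathcal AF=F+\kappa(\operatorname{tr}F)I$, the Euler–Lagrange equation is
$$\operatorname{div}(\mathcal A\nabla v)=\nabla\Phi(v).\tag{4.3}$$
By (4.2), $\nabla v$ is bounded in $L^2$ on unit discs, and interior estimates bound it in $L^\infty$. Let $m_n$ be the supremum of the derivatives of $v$ of order $n$, and put $y(z)=\sum_{n\ge1}m_nz^n/n!$. Apply the interior estimate
$$\|\nabla w\|_\infty\le C\|w\|_\infty+C\|\operatorname{div}\mathcal A\nabla w\|_\infty$$
to the derivatives of $v$. By Faà di Bruno's formula, $y'$ is majorized coefficientwise by $C+Cy+C/(1-Cy)$. Cauchy's method of majorants gives
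$$m_n\le C^nn!\qquad(n\ge1).\tag{4.4}$$
In particular, $\mathfrak e$ is uniformly Lipschitz. Also, by interpolation, a local $L^2$ bound $Ce^{-cL}$ implies pointwise bounds of the same form on derivatives. We use this without comment.

Finally, for a kink profile $\mathfrak k(s)=m+q(s)e_j$,
$$\int\big(|z'|^2+D^2\Phi(\mathfrak k)z\cdot z\big)ds\ge c\|z\|_{H^1}^2\qquad\text{for }z\perp\mathfrak k'.\tag{4.5}$$
Indeed, the transverse potential is positive. The longitudinal operator has positive essential spectrum and the positive zero mode $q'$.

### 4.2. Proof of the coarse location of the walls

For type $j$ we use the coordinates $t=e_j\cdot x$, $s=n_j\cdot x$. A *graph* of type $j$ is a curve $s=h(t)$ with Lipschitz constant at most $1/100$.

**Lemma 4.1.** *There are constants $\eta,R$ with the following property. Call $x$ good if $\mathfrak e<\eta$ on $B(x,R)$. After a translation, there are graphs $Y_{j,k}$ of type $j$, $k\in\mathbb Z$, such that:*

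*(a) a good point has $v_j\ge k\pi$ if it lies above $Y_{j,k}$, and $v_j<k\pi$ if it lies below;*

*(b) each $x\in Y_{j,k}$ is within $C+r(x)/100$ of the line $\theta s=k\pi$.*

*Proof.* Put $\epsilon=10^{-3}$. The lines $v_j\in\pi\mathbb Z$ meet $\mathcal H$ only at midpoints of edges of type $j$. Hence, where $v_j\in\pi\mathbb Z$ and $\mathfrak e<\eta$, we have $|\nabla v_j-g(0)n_j|\le C\sqrt\eta$. Fix $\eta$ so small that $\partial_dv_j>0$ at such points for all unit vectors with $d\cdot n_j\ge\epsilon$, and so that $v\notin\mathcal R$ wherever $\mathfrak e<\eta$. By (4.2) and the Lipschitz bound, the set $\{\mathfrak e\ge\eta\}$ is covered by $N=N(\eta)$ unit discs per cell, centered in that set.

We claim that for good points $x,y$ with $(y-x)\cdot n_j\ge4\epsilon|y-x|$,
$$v_j(x)\ge k\pi\ \Longrightarrow\ v_j(y)\ge k\pi.\tag{4.6}$$

Suppose first that $|x-y|\le2\ell$, with $3\epsilon$ in place of $4\epsilon$. Consider the broken lines $x\to z\to y$, where $z$ lies on the perpendicular bisector within $\epsilon|x-y|/2$ of the midpoint. Their directions satisfy $d\cdot n_j\ge\epsilon$. Each of the at most $CN$ relevant discs subtends an angle $O(1/R)$ from $x$ and from $y$. So it blocks a fraction at most $C/(\epsilon R)$ of the points $z$. For $R$ a large multiple of $N/\epsilon$, some broken line avoids all the discs. Along it $v_j$ can cross $k\pi$ only upward, which gives (4.6).

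Comparing areas, every point is within a bounded distance of a good point. A longer segment can therefore be replaced by a chain of good points with steps between $\ell/3$ and $2\ell$, and directions changed by at most $\epsilon$. The claim follows.

Define $Y_{j,k}$ by
$$h(t)=\inf\{s'+|t-t'|/100:\ (t',s')\text{ is good and }v_j(t',s')\ge k\pi\}.$$
This is finite because $v_j-\theta s$ is bounded, and (a) follows from (4.6). Lattice translations permute these graphs as they permute the lines of $\mathcal N$.

The graphs $Y_{1,0}$ and $Y_{2,0}$ intersect, and we move an intersection point to $0$. Suppose that a disc around $0$ of sufficiently large fixed radius misses $Y_{3,0}$. If the disc lies above $Y_{3,0}$, it contains a good point above all three graphs. There $v_1,v_2,v_3\ge0$, so $v=0$, which is impossible at a good point. If it lies below, we find a point with $v_1,v_2,v_3<0$, which is also impossible.

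Thus all three graphs pass within $C$ of $0$. By periodicity, $Y_{j,k}$ passes within $C$ of every lattice point on its line. This gives (b). ∎

By (b), when $r(x)$ is large, the disc $B(x,r(x)/3)$ meets at most one of the graphs. By (a), $v$ maps the good points of this disc into one closed triangle if it meets none. If it meets one, $v$ maps the good points above and below it into two adjacent closed triangles.

### 4.3. Proof of the straightness of the walls

**Lemma 4.2.** *There are $\eta_1,L_0>0$ with the following property. Let $v$ satisfy (4.3), (4.4), and $\mathfrak e\le\eta_1$ on $B=B(x_0,L)$, where $L\ge L_0$.*

*(a) If $v(B)$ lies in a closed triangle with center $a$, then $|\partial^\nu(v-a)|\le C_\nu e^{-cL}$ on $B(x_0,L/2)$ for every multi-index $\nu$.*

*(b) Let a graph $Y$ of type $j$ pass through $x_0$. Suppose that $v$ maps the parts of $B$ above and below $Y$ into two closed triangles, lying above and below a common side in $\{v_j=k\pi\}$. Then for some $\beta$,*
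$$|\partial^\nu(\partial_tv+\beta\partial_sv)|\le C_\nu e^{-cL}\quad\text{on }B(x_0,L/5).$$

*Proof.* Given $\delta$ and $\rho$, compactness shows that for small $\eta_1$ the map $v$ is $\delta$-close in $C^3$ to a flat state on each disc of radius $\rho$ in $B$.

(a) These flat states stay within $\delta$ of the triangle. So $w=v-a$ is as small as we wish on $B(x_0,0.9L)$, and $\nabla\Phi(v)\cdot w\ge c|w|^2$ there. Test (4.3) with $\omega^2w$, where $\omega=e^{c'(0.9L-|x-x_0|)}-1$. This gives $\int\omega^2|w|^2\le C\int|\nabla\omega|^2|w|^2$. For small $c'$ we obtain $\int\omega^2|w|^2\le CL^2$, which proves (a).

(b) Write $x_0=(t_0,s_0)$ and $Y=\{s=h(t)\}$. On $Y$ we have $v_j=k\pi$, so the nearby flat states are kinks centered near $Y$. In the square $|t-t_0|,|s-s_0|\le L/2$, part (a) shows that $v$ approaches the two wells exponentially in $|s-h(t)|$.

Modify $v$ for $|s-s_0|\ge L/4$ so that it equals these wells for $|s-s_0|\ge L/2$. This produces errors $O(e^{-cL})$ in (4.3) and its derivatives, which we suppress in the identities below. On each line $t=\text{const}$, the map $v$ and its derivatives of order at most two are then $\delta'$-close to those of the kink centered at $h(t)$. This holds both uniformly and in $L^2(ds)$, with $\delta'$ as small as we wish.

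Norms and inner products now refer to $ds$. Put $Z=\partial_sv$ and
$$\mathfrak p(y)=(\mathcal A\nabla y)e_j=\partial_ty+\kappa(\operatorname{div}y)e_j .$$
For a kink $\mathfrak p(Z)=0$, so $\|\mathfrak p(Z)\|\le C\delta'$. Equation (4.3) and integration by parts give
$$\langle Z,\mathfrak p(\partial_tv)\rangle-\langle\partial_tv,\mathfrak p(Z)\rangle=\int\partial_s\big(\tfrac12\mathcal A\nabla v:\nabla v+\Phi(v)\big)ds=0.\tag{4.7}$$

For constant $\beta$, the field $y=\partial_tv+\beta Z$ solves the linearized equation. Hence $F(t,\beta)=\langle y,\mathfrak p(y)\rangle$ satisfies
$$\partial_tF=\int\big(\mathcal A\nabla y:\nabla y+D^2\Phi(v)y\cdot y\big)ds,\qquad\partial_\beta F=2\langle y,\mathfrak p(Z)\rangle,$$
where the second formula uses (4.7).

Choose $\beta(t)$ so that $y\perp Z$. Put $\Lambda^2=\|\partial_ty\|^2+\|y\|_{H^1}^2$, where $\partial_t$ is taken at fixed $\beta$. Then $\partial_tF\ge c\Lambda^2$ by (4.5). Differentiating the orthogonality relation gives $|\beta'|\le C\Lambda$, so $|\beta'\partial_\beta F|\le C\delta'\Lambda^2$. Restoring the errors, $\mathcal F(t)=F(t,\beta(t))$ satisfies
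$$\mathcal F'\ge c\Lambda^2-Ce^{-cL},\qquad|\mathcal F|\le C\Lambda^2\le C\qquad(|t-t_0|\le L/2).$$

A positive value of $\mathcal F$ above $Ce^{-cL}$ grows exponentially to the right. A negative value below $-Ce^{-cL}$ grows exponentially to the left. Since $\mathcal F$ is bounded, $|\mathcal F|\le Ce^{-cL}$ for $|t-t_0|\le L/4$, with a smaller $c$. The integral of $\Lambda^2$ over this interval is then exponentially small, and so is the variation of $\beta(t)$. Take $\beta=\beta(t_0)$. ∎

In case (b), $Y$ is a level curve of $v_j$ on which $\partial_sv_j\ge c$. Consequently $h'=\beta+O(e^{-cL})$ near $t_0$, and the values of $\beta$ obtained at points of $Y$ a unit distance apart differ by $O(e^{-cL})$.

### 4.4. Proof of the structure of ground states

*Step 1: there are no defects away from the junctions.* We claim that
$$\sup\{\mathfrak e(x):r(x)\ge\rho\}\to0\quad\text{as }\rho\to\infty,\tag{4.8}$$
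uniformly over $\theta$ and the minimizers.

Otherwise there are minimizers and points with $r\to\infty$ at which $\mathfrak e$ is bounded below. Recenter at these points, subtract vectors of $\mathcal R$, and pass to a limit $v$ on $\mathbb R^2$. It has $0<\int X(v)<\infty$, so $\mathfrak e\to0$ at infinity. By (4.1), no compactly supported perturbation lowers its excess.

At most one graph survives in the limit. Every point outside a compact set is good for the approximating minimizers eventually. So the conclusions of Lemma 4.1(a) pass to the limit there, with closed triangles.

If no graph survives, Lemma 4.2(a) shows that $v$ converges exponentially to a well. Replacing $v$ by this well on a large disc gives $\int X(v)=0$, a contradiction.

If a graph survives, apply Lemma 4.2(b) at its distant points with $L=|x|/2$. The resulting values of $\beta$ converge exponentially as $t\to\pm\infty$. Both limits vanish, because $\mathfrak e\to0$ forces $\partial_tv\to0$ on the graph. Using Lemma 4.2(a) away from the graph, we get $|\partial_tv|\le Ce^{-c|x|}$ everywhere. Integrating in $t$, there are $h_\pm$ such that
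$$v=m+q(s-h_\pm)e_j+O(e^{-c|x|})\quad\text{in }C^1\text{ for }\pm t\ge0 .$$

Let $\tilde h$ be affine on $[-\rho/2,\rho/2]$ and equal to $h_\pm$ beyond. Replace $v$ on $B(0,\rho)$ by $m+q(s-\tilde h(t))e_j$, interpolating in a unit annulus. The excess of this tilted kink is $\frac12(1+\kappa)\tau\tilde h'^2$ per unit length. So the new excess in $B(0,\rho+1)$ is $O(1/\rho)$. Letting $\rho\to\infty$ again gives $\int X(v)=0$. This proves (4.8).

*Step 2: the walls.* By (4.8), all points with $r\ge C$ are good and have $\mathfrak e\le\eta_1$. Work in $D_j$, and write $Y_{j,0}=\{s=h(t)\}$. Apply Lemma 4.2(b) on this graph with $L=r/3$, and Lemma 4.2(a) at points at distance at least $r/50$ from the graphs. Let $\beta_j$ be the value of $\beta$ at $t=\ell/2$. Summing the differences of neighboring values of $\beta$ gives
$$|\partial^\nu(\partial_tv+\beta_j\partial_sv)|\le C_\nu e^{-cr}\ \text{ on }D_j,\qquad h(t)=h_j+\beta_jt+O(e^{-cr}),\tag{4.9}$$
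where $h_j=h(\ell/2)-\beta_j\ell/2$.

Since $h(0)$ and $h(\ell)$ are bounded, $|h_j|\le C$ and $|\beta_j|\le C/\ell$. All the graphs therefore lie within a bounded distance of $\mathcal N$. Lemmas 4.1(a) and 4.2(a) now give part (i) at large distance from $\mathcal N$, and the bound on $\nabla v$ gives it elsewhere.

Let $U_j(s)$ be the value of $v$ at the point $(\ell/2,s+h(\ell/2))$ for $|s|\le\ell/10$. Continue it smoothly so that it equals the wells for $|s|\ge\ell/5$. Where $|s|\ge r/10$, both $v$ and $W_j$ are exponentially close to the same well. Where $|s|\le r/10$, integrate (4.9) along the line of slope $\beta_j$ up to $t=\ell/2$. This proves the estimate on $v-W_j$.

By (4.8), $z=U_j-\mu_j-qe_j$ tends to zero in $H^2$ as $\theta\to0$, and $e_j\cdot z(0)=0$. By (4.3) and (4.9),
$$U_j''+\kappa(n_j\cdot U_j'')n_j-\nabla\Phi(U_j)=O(\theta)\quad\text{in }L^2 .$$
By (4.5), the linearization of the left side at the kink is Fredholm, with kernel spanned by $q'e_j$. Hence $\|z\|_{H^2}\le C\theta+C\|z\|_{H^2}^2$. So $\|z\|_{H^2}\le C\theta$, which completes part (ii).

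*Step 3: the energy.* Let $\mathcal X(\ell)$ be the minimal excess. Given large $\ell,\ell'$, put $\rho=\min(\ell,\ell')/4$. From a minimizer for $\ell$ we build a competitor for $\ell'$. Keep the minimizer in the discs of radius $\rho$ about the junctions. Elsewhere use kinks whose offsets interpolate affinely between $h(\rho)$ and $h(\ell-\rho)$.

These walls have excess $O(1/\rho)$, since the offsets are bounded. By part (ii), the pieces differ by $O(1/\rho)$ in $H^1$ on unit annuli around the discs, and by exponentially small amounts along the sides of the rhombi. Gluing therefore costs $O(\rho^{-2})$. Thus $\mathcal X(\ell')\le\mathcal X(\ell)+C/\rho$, and the same holds with $\ell$ and $\ell'$ exchanged. So $\mathcal X(\ell)$ converges at the rate $1/\ell$, and (4.1) gives part (iii). ∎

### 4.5. Proof of the hopping estimates

By (4.4), $v$ extends holomorphically to $|\operatorname{Im}x|<c$, with $|v(x+iy)-v(x)|\le C|y|$. By Theorem 2.1(i), $\mathfrak u$ is bounded for real $b$. Rescaling and shifting the contour in the Fourier integrals proves (i).

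Theorem 2.1(i) also shows that the mean of $|b+\mathfrak u(b)-a(b)|$ is $O(\theta)$. Up to $O(\theta)$, we may therefore replace $b+\mathfrak u(b)$ by $a(b)$ in Fourier coefficients and mean squares. Now
$$a(b)-b=\frac23\sum_je_j\Big(\pi\Big\lfloor\frac{b_j}\pi\Big\rfloor+\frac\pi2-b_j\Big)=\frac23\sum_je_j\sum_{k\ge1}\frac{\sin2kb_j}k,$$
which proves (ii).

The function $f$ vanishes at all wells, which gives the statement on the diagonal amplitudes. The function $f(a(b)-a_0)$ has modulus $3$ on half of the triangles and vanishes on the others. Its mean square is thus $9/2$.

On the triangle centered at $a_0$, the variable $K_j\cdot(b-a_0)$ has a triangular distribution on $[-\frac{2\pi}3,\frac{2\pi}3]$. The mean of $e^{-iK_j\cdot(b-a_0)}$ there is $27/(4\pi^2)$. So the coefficient at $K_j$ is $\frac32\cdot\frac{27}{4\pi^2}\,e^{-iK_j\cdot a_0}$, while the unrelaxed one is $e^{-iK_j\cdot a_0}$. The fraction in (iii) is $3(81/8\pi^2)^2/(9/2)$. The other entry is treated in the same way. ∎

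### 4.6. Proof of the network model

*Step 1: modes on a wall.* For real $\xi$, the essential spectrum of $\mathfrak h_j(\xi)$ avoids the gap. The free part of $\mathfrak h_j(\xi)$ squares to $\xi^2-\partial_s^2$. So for large $|\operatorname{Re}\xi|$, $|\operatorname{Im}\xi|\le1$, and $E$ in the gap, $\mathfrak h_j(\xi)-E$ has a uniformly bounded inverse from $L^2$ to $H^1$. In particular no branch is constant. By analyticity, a compact part of the gap contains only finitely many nonregular energies. Fix a regular energy $E_0$.

The potential $V_j=\mathcal V(W_j,\nabla W_j)$ is constant along the unit vector $d_j$ parallel to $e_j+\beta_jn_j$. From now on, $(t,s)$ are orthonormal coordinates with origin $h_jn_j$ and $t$ along $d_j$. The operator $H_j=-i\gamma\cdot\nabla+V_j$ can be written as
$$H_j-E=\gamma(d_j)\big(-i\partial_t-A(E)\big),$$
where $A(E)$ acts in $s$ and $A'(E)=\gamma(d_j)$. By Theorem 2.1(ii), $A(E)$ is within $O(\theta)$ of its value for the ideal wall, as an operator from $H^1$ to $L^2$. For real $E$ it is symmetric for the flux form $[\phi,\phi']=\langle\phi,\gamma(d_j)\phi'\rangle$.

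For the ideal wall at $E_0$, analytic Fredholm theory gives $\alpha_0>0$ such that the spectrum of $A$ in $|\operatorname{Im}\xi|\le2\alpha_0$ consists of the channel momenta. The slopes of the branches are the eigenvalues of the flux form on the eigenspaces. By regularity the form is definite on each eigenspace, so there are no Jordan blocks.

Let $\Pi^\pm$ be the Riesz projections for the eigenvalues of positive and negative type. They continue analytically to $E$ near $E_0$ and persist for small $\theta$. For real $E$, their ranges are definite and mutually orthogonal for the flux form. The projections are also bounded and analytic in spaces with weight $e^{c|s|}$, since conjugation by this weight changes $A$ by $O(c)$.

Choose $\iota^\pm(E):\mathbb C^{M_j^\pm}\to\operatorname{Ran}\Pi^\pm$ with $[\iota^\pm z,\iota^\pm z]=\pm|z|^2$ at $E_0$, converging as $\theta\to0$. Transport them by $(\iota^\pm)'=(\Pi^\pm)'\iota^\pm$. Then $\Pi^\pm(\iota^\pm)'=0$, so the normalization persists for real $E$. The relation $A\iota^\pm=\iota^\pm\Xi_j^\pm$ defines Hermitian matrices. Differentiating it and pairing with $\iota^\pm$ in the flux form gives
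$$\pm(\Xi_j^\pm)'=(\iota^\pm)^*\iota^\pm\ge1.\tag{4.10}$$
A *mode* with amplitudes $z^\pm$ is the solution $\sum_\pm\iota^\pm e^{it\Xi_j^\pm}z^\pm$.

We use two facts, uniformly for small $\theta$ and real $E$ near $E_0$.

**(W)** For $0<\alpha\le\alpha_0$, the operator $H_j-E$ is invertible from $e^{\pm\alpha t}H^1$ to $e^{\pm\alpha t}L^2$. If a source lies in both spaces, the two solutions differ by a mode. This follows by Fourier transformation in $t$ and the residue theorem.

**(B)** The bulk operator $H_a-E$ is invertible from $e^{-\omega}H^1$ to $e^{-\omega}L^2$ whenever $\omega$ has a small Lipschitz constant. This follows by conjugation and a Neumann series.

*Step 2: scattering at a junction.* Six walls leave the origin. The three forward ones are $W_j$. The three backward ones are their translates by $-\ell e_j$, conjugated by $P_{\ell e_j}$. On these we measure $t$ from the translate of the point $t=\ell_j$, which lies within $O(1)$ of the origin.

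Let $\mathcal C$ be the Voronoi hexagon of $0$ in $\mathcal R_\theta$. Define $V^\circ=V$ on $\mathcal C$. Outside $\mathcal C$, let $V^\circ$ equal the corresponding wall potential in each $60^\circ$ sector centered at $\pm e_j$. Put $H^\circ=-i\gamma\cdot\nabla+V^\circ$.

By Theorem 2.1, $V^\circ$ is within $Ce^{-c|x|}$ of a wall potential at angles up to $25^\circ$ from a ray. It is within $Ce^{-c|x|}$ of a bulk potential at angles at least $5^\circ$ from all rays. Also $|V^\circ-V|\le Ce^{-c\ell}$ within distance one of $\mathcal C$. Along our subsequence $V^\circ$ converges locally to the potential of the *limiting junction*, which has ideal walls and obeys the first two estimates.

The outgoing amplitudes $\mathbf b\in\mathbb C^M$ are $z^+$ on forward rays and $z^-$ on backward rays. The remaining amplitudes $\mathbf a\in\mathbb C^M$ are incoming. For each ray take a cutoff $\zeta$ that vanishes near $0$ and at angles above $25^\circ$, and equals one at angles below $20^\circ$ when $|x|\ge2$. Let $\psi(\mathbf a,\mathbf b)$ be the sum of the six modes multiplied by these cutoffs. Then $(H^\circ-E)\psi$ decays exponentially.

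Put $\langle x\rangle=\max_j|d_j\cdot x|$, and let $L^2_\alpha$ and $H^1_\alpha$ carry the weight $e^{\alpha\langle x\rangle}$. Fix any sufficiently small $\alpha>0$. We record three properties.

First, an angular partition of unity has gradients $O(1/|x|)$. With (W) and (B) it gives, for a fixed large $\rho$,
$$\|w\|_{H^1_\alpha}\le C\|(H^\circ-E)w\|_{L^2_\alpha}+C\|w\|_{L^2(B(0,\rho))}.\tag{4.11}$$

Second, for $\phi\in\psi(\mathbf a,\mathbf b)+H^1_\alpha$ and $\phi'\in\psi(\mathbf a',\mathbf b')+H^1_\alpha$, Green's formula gives
$$\langle(H^\circ-E)\phi,\phi'\rangle-\langle\phi,(H^\circ-E)\phi'\rangle=i(\mathbf b^*\mathbf b'-\mathbf a^*\mathbf a').\tag{4.12}$$

Third, every solution $\phi\in H^1_{-\alpha}$ of $(H^\circ-E)\phi=0$ lies in some $\psi(\mathbf a,\mathbf b)+H^1_\alpha$. To see this, cut $\phi$ off to a bulk sector, with the cutoff varying at angles between $5^\circ$ and $10^\circ$. Apply (B) with $\omega=-\alpha\langle x\rangle$ at angles below $10^\circ$ and $\omega=\alpha\langle x\rangle$ at angles above $15^\circ$, interpolated in between. This puts $\phi$ in $H^1_\alpha$ at angles above $15^\circ$. Now apply (W) to each $\zeta\phi$.

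In particular, eigenfunctions of the limiting junction with energies near $E_0$ lie in $H^1_\alpha$. By (4.11), the normalized ones form a precompact set in $L^2$. So there are only finitely many such eigenvalues. Let $\mathcal Z$ consist of the nonregular energies and the eigenvalues of the limiting junction. Take $E_0\notin\mathcal Z$, and work on a small closed interval that avoids $\mathcal Z$ and contains $I$ in its interior.

We claim that
$$\mathcal L(w,\mathbf b)=(H^\circ-E)\big(w+\psi(0,\mathbf b)\big)$$
is an isomorphism from $H^1_\alpha\oplus\mathbb C^M$ onto $L^2_\alpha$, with inverse bounded uniformly for small $\theta$.

Suppose that $\mathcal L$ tends to zero on a normalized sequence, with $\theta\to0$ and convergent energies. A weak limit solves the limiting equation with $\mathbf a=0$. By (4.12) it has $\mathbf b=0$, and it then vanishes because the energy is not an eigenvalue. This contradicts (4.11), so $\mathcal L$ is uniformly bounded below.

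An element $\phi\in L^2_{-\alpha}$ annihilating the range solves the homogeneous equation, so it has amplitudes $\mathbf a',\mathbf b'$. Pairing with $\mathcal L(0,\mathbf b)$ gives $\mathbf b'=0$. Then (4.12) gives $\mathbf a'=0$, and the lower bound gives $\phi=0$. The claim follows.

Thus each $\mathbf a$ determines a unique solution
$$\phi_{\mathbf a}=\psi(\mathbf a,S\mathbf a)+w_{\mathbf a},\qquad\|w_{\mathbf a}\|_{H^1_\alpha}\le C|\mathbf a| .$$
The matrix $S$ is independent of $\alpha$, and it is unitary by (4.12). It is uniformly analytic in $E$ because $\mathcal L$ is. Passing to weak limits shows that it converges to the matrix of the limiting junction. This proves part (i).

*Step 3: comparison of the spectra.* The definition of $D$ says that $\mathbf a=D\mathbf b$ exactly when the modes on each forward and backward pair of rays join into one mode satisfying the Bloch condition.

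Put $\mathcal U=SD$. By (4.10) and the bound on $S'$,
$$\ell/2\le-i\,\mathcal U^*\mathcal U'\le C\ell .$$
So the eigenphases of $\mathcal U$ increase at speeds comparable to $\ell$, and an interval of length $c/\ell$ contains at most $M$ roots of (3.1).

Let $N_S(E,\rho)$ and $N_H(E,\rho)$ count the roots and the eigenvalues within $\rho$ of $E$. For $\rho\le\ell^{-2}$, there is a space of dimension $N_S(E,\rho)$ on which $|(1-\mathcal U(E))\mathbf b|\le C\ell\rho|\mathbf b|$. Conversely, such a space of dimension $p$ forces $N_S(E,C'\rho)\ge p$.

Let $\chi$ be a smooth cutoff supported within distance one of $\mathcal C$, whose lattice translates sum to one. Given $\mathbf b$, put $\mathbf a=D\mathbf b$ and
$$\Psi=\sum_{\lambda\in\mathcal R_\theta}e^{ik\cdot\lambda}P_\lambda(\chi\phi_{\mathbf a})(\cdot-\lambda).$$
On each side of $\mathcal C$, the modes of the two adjacent terms agree up to $C|(1-\mathcal U)\mathbf b|$. Using Step 2 with one fixed weight, we obtain $c_1>0$ such that, on a cell,
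$$\|(H-E)\Psi\|\le C|(1-\mathcal U)\mathbf b|+Ce^{-c_1\ell}|\mathbf b|,\qquad\|\Psi\|\ge c|\mathbf b| .$$
The spectral theorem gives
$$N_S(E,\rho)\le N_H(E,C\ell\rho)\qquad(e^{-c_1\ell}\le\rho\le\ell^{-2}).\tag{4.13}$$

For the converse, let $\Psi$ belong to the spectral subspace of $H(k)$ for $[E-\rho,E+\rho]$, where $\rho\ge e^{-c_1\ell}$. We may decrease $c_1$ below, depending only on $\alpha_0$ and the decay rates already fixed. By (B), the local $H^1$ norms of $\Psi$ at distance at least $\ell/30$ from $\mathcal N$ are $O(\rho)\|\Psi\|$.

Cut $\Psi$ off to a square of side $\ell/5$ about the midpoint of wall $j$. Applying $H_j-E$ produces a source of size $O(\ell\rho)\|\Psi\|$, apart from commutator terms of size $O(\|\Psi\|)$ at the two ends of the square. Split the source at $t=\ell/2$. Solve for the left part with decay $e^{-\alpha_0t}$ to the right, and for the right part with decay to the left. By (W), near the side of $\mathcal C$ the function $\Psi$ equals a mode up to an error $O(\ell^2\rho)\|\Psi\|$.

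These three modes and the Bloch condition define amplitudes $\mathbf b$ and $\mathbf a=D\mathbf b$, depending linearly on $\Psi$. Now use Step 2 with the smaller weight $\alpha\le c_1/(20M+20)$. The function $\phi=\chi\Psi+(1-\chi)\psi(\mathbf a,\mathbf b)$ satisfies
$$\|(H^\circ-E)\phi\|_{L^2_\alpha}\le Ce^{\alpha\ell}\rho\|\Psi\| .$$
Apply the bound on $\mathcal L^{-1}$ to $\phi-\phi_{\mathbf a}$. It gives
$$|(1-\mathcal U)\mathbf b|\le Ce^{\alpha\ell}\rho\|\Psi\|,\qquad\|\Psi\|\le C\sqrt\ell\,|\mathbf b|+Ce^{\alpha\ell}\rho\|\Psi\| .$$
Put $K=e^{2\alpha\ell}$. For $\rho\le K^{-2}$ the map $\Psi\mapsto\mathbf b$ is therefore injective. Together with (4.13), we conclude that
$$N_H(E,\rho)\le N_S(E,K\rho),\qquad N_S(E,\rho)\le N_H(E,K\rho)\qquad(e^{-c_1\ell}\le\rho\le K^{-2}).\tag{4.14}$$

*Step 4: matching.* If $M=0$, then (4.14) excludes eigenvalues. Otherwise the roots split into groups of at most $M$, separated by gaps at least $c/\ell$. Put $\rho_i=K^{5i}e^{-c_1\ell}$.

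For each group, some range $[\rho_i,\rho_{i+1})$ with $0\le i<M$ contains none of the gaps between its consecutive roots. The group then splits into clusters of diameter at most $\rho=M\rho_i$, at mutual distances at least $K^5\rho_i$. If a cluster has $p$ roots and contains $E$, then (4.14) gives
$$p=N_S(E,\rho)\le N_H(E,K^2\rho)\le N_S(E,K^3\rho)=p .$$
The intervals $[E-K^2\rho,E+K^2\rho]$ belonging to different clusters are disjoint. They contain all the eigenvalues, because each eigenvalue is within $K\rho_0$ of a root. By the choice of $\alpha$, their lengths are at most $e^{-c_1\ell/2}$. This proves part (ii).

For Corollary 3.1, the number of roots in $[E_1,E_2]$ differs by at most $M$ from $1/2\pi$ times the increment of $\arg\det\mathcal U$. That increment is
$$\sum_{j,\pm}\ell_j\big|\operatorname{tr}\Xi_j^\pm(E_2)-\operatorname{tr}\Xi_j^\pm(E_1)\big|+O(1).$$
Parts (i) and (ii) give the counting formula, and (4.10) gives the last statement. ∎

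## Appendix A. Stacking Energy of Graphene

We prove Proposition 2.1. Analyticity and symmetry are clear. By symmetry we may take $(v_1,v_2,v_3)=(A,B,C-\pi)$, with $0\le A\le B\le C$ and $A+B+C=\pi$. Put $D=C-B$. The set $D=0$ is half an edge, and $\operatorname{dist}(v,\mathcal H)\le D/\sqrt3$.

Let $g_0(s)=(2|\cos s|-1)_+$. Trigonometric identities give
$$2\Phi(A,0)=g_0(A)^2\big(1+4p_2(1+\cos A)-p_3(1+2\cos A)^2\big),$$
$$2\Phi(A,D)-2\Phi(A,0)=2(1-\cos D)\,\Theta,$$
where
$$\Theta=2\cos A+2p_2(1+\cos D-\cos3A)+4p_3(1+\cos D)\cos2A .$$
The first formula shows that $0.73\,g_0^2\le g^2\le(1+8p_2)g_0^2$. In particular $\Phi>0$ on the open edges.

Write $g_A,g_B,g_C$ for the values of $g_0$ at $A,B,C$. Since $|\Sigma|^2=\sum_jg(v_j)^2+\frac12\sum_{i<j}g(v_i)g(v_j)$,
$$2Q\ge2(1-\cos D)\Theta-(1+8p_2)\Omega,\qquad\Omega=g_B^2+g_C^2+\tfrac12(g_Ag_B+g_Ag_C+g_Bg_C).$$

*Case $C\le2\pi/3$.* Put $\delta=\pi/3-A$. The inequalities $A\le B$ and $C\le2\pi/3$ read $D\le3\delta$ and $D+\delta\le2\pi/3$. Hence $D\le\pi/2$.

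Here $g_C=0$. Since $g_0$ has Lipschitz constant $\sqrt3$, we have $g_A\le\sqrt3\,\delta$ and $g_B\le\frac{\sqrt3}2(D-\delta)_+$. Therefore
$$\Omega\le\tfrac34D(D-\delta)_+\le D^2/2 .$$
The quantity $2\cos A+2p_2(1-\cos3A)$ is concave in $\cos A\in[\frac12,1]$. Checking the endpoints shows that it is at least $1+4p_2$. So $\Theta\ge1+4p_2-4p_3$. Using $2(1-\cos D)\ge8D^2/\pi^2$, we obtain
$$2Q\ge\Big(\frac8{\pi^2}(1+4p_2-4p_3)-\frac{1+8p_2}2\Big)D^2\ge\frac{D^2}8 .$$

*Case $C>2\pi/3$.* Now $A<\pi/6$, and $g_A,g_B,g_C$ lie in $(0,1]$, with $g_A$ the largest. Let $\varsigma$ be their sum, and put $Y=4\cos A(1-\cos D)$. Then
$$Y+g_A^2=\sum_j(4\cos^2v_j-1)=g_A^2+g_B^2+g_C^2+2\varsigma .$$
The sum of the three pairwise products is at most $\varsigma$. Hence $Y-\Omega\ge\frac32\varsigma$ and $\Omega\le\frac76\varsigma$. Also $\Theta\ge2\cos A-2p_2\ge0.88\cdot2\cos A$. It follows that
$$2Q\ge0.88\,Y-1.8\,\Omega=0.88(Y-\Omega)-0.92\,\Omega\ge0.24\,\varsigma\ge0.24(\sqrt3-1).$$

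In both cases $Q\ge c\operatorname{dist}(v,\mathcal H)^2$. This also gives $\Phi>0$ off $\mathcal H$. ∎
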